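\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}

\title{Coupled K\"ahler-Einstein metrics on arbitrary compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ft}{\mathfrak{t}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\div{\operatorname{div}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\vol{\operatorname{vol}}
\newcommand\MA{\operatorname{MA}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\Ding{\operatorname{Ding}}
\newcommand\Fut{\operatorname{Fut}}
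\newcommand\av{\operatorname{av}}

\begin{document}
\maketitle

\begin{abstract}
Coupled K\"ahler-Einstein metrics have so far been confined to manifolds whose first Chern class has a sign. We show that the theory extends to all compact K\"ahler manifolds when one of the metrics enters the equation with the opposite sign, and we prove a uniform Yau-Tian-Donaldson correspondence in this generality. The stability condition is expressed by volumes of adjoint classes. The manifold need not be projective and may have holomorphic vector fields. In the absence of vector fields, every K\"ahler metric of constant scalar curvature is a limit of coupled K\"ahler-Einstein metrics. On toric manifolds the criterion interpolates between Hultgren's barycenter condition and Donaldson's condition for constant scalar curvature.
\end{abstract}

\section{Introduction}
There are two main theories of canonical metrics on a compact K\"ahler manifold $X$. The K\"ahler-Einstein equation is a Monge-Amp\`ere equation. On Fano manifolds it is governed by the Ding functional, which is convex along geodesics \cite{Berndtsson}, and it is solvable exactly in the K-polystable case \cite{CDS,Tian}. It only makes sense when $c_1(X)$ is definite or zero. The equation for constant scalar curvature K\"ahler (cscK) metrics makes sense in every K\"ahler class, but it is of fourth order. Here existence has recently been characterized by uniform versions of K-stability \cite{BJ25,DZ25,Trusiani}, building on \cite{ChenCheng}, while the non-uniform conjecture has been disproved \cite{Liu}.

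Hultgren and Witt Nystr\"om \cite{HWN} enlarged the first theory by studying the system
\begin{equation}
\label{eq:cKE}
\Ric\omega_1=\ldots=\Ric\omega_k=\pm\sum_i\omega_i .
\end{equation}
They conjectured that in the Fano case its solvability is a stability condition on the classes $[\omega_i]$. Hultgren \cite{Hultgren} proved this for toric manifolds, where the condition says that the barycenters of the associated polytopes add up to zero. For rational classes on a general Fano manifold, a uniform version is due to Fujita and Hashimoto \cite{FH} (see also \cite{Zhang,AN}). The classes $[\omega_i]$ need not be proportional to $c_1(X)$, but $c_1(X)$ must still be definite. The extension to other manifolds in \cite{DP} is again of fourth order. Moreover, it has not been clear how \eqref{eq:cKE} is related to the cscK equation. This question is raised in \cite{Hultgren} for toric surfaces.

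The purpose of this paper is to remove the restriction on $c_1(X)$, and to show that doing so connects the two theories. Let $X$ be any connected compact K\"ahler manifold of dimension $n$. A \emph{mixed decomposition} of $c_1(X)$ consists of K\"ahler classes $\alpha_1,\ldots,\alpha_k$ and $\beta$, where $k\geq1$, such that
$$ c_1(X)=\alpha_1+\ldots+\alpha_k-\beta. $$
Every $X$ has mixed decompositions. We say that $(\alpha_i;\beta)$ admits a \emph{coupled K\"ahler-Einstein metric} if there are K\"ahler forms $\omega_i\in\alpha_i$ and $\eta\in\beta$ with
\begin{equation}
\label{eq:Mixed}
\Ric\omega_1=\ldots=\Ric\omega_k=\Ric\eta=\sum_i\omega_i-\eta .
\end{equation}

To formulate the stability condition, let $G$ be the connected group of automorphisms generated by the holomorphic vector fields that have a zero. It is a linear algebraic group \cite{Fujiki}, and these vector fields are exactly the holomorphic gradients $\nabla v$ of complex valued functions, for any K\"ahler metric \cite{LS}. Fix a maximal compact torus $T\subset G$. Let $\ft$ be the space of holomorphic vector fields $\xi$ with $\Im\xi$ in the Lie algebra of $T$, and let $g_\xi$ be the time one flow of $\Re\xi$. Choose $T$-invariant K\"ahler forms $\theta_i\in\alpha_i$ and $\theta\in\beta$, and let $\Omega$ be the probability volume form with $\Ric\Omega=\sum_i\theta_i-\theta$. If $v_i$ and $f$ are the potentials of $\xi\in\ft$ with respect to $\theta_i$ and $\theta$, each with mean value zero for its own metric, then
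$$ \Fut(\xi)=\div_\Omega\xi+\sum_i v_i-f $$
is holomorphic, hence constant. This is the analogue of the coupled Futaki invariant of \cite{FZ}.

By a \emph{model} we mean a manifold $\X$ obtained from $X\times\PP^1$ by successively blowing up smooth $T\times S^1$-invariant centers in the fiber over $0$, such that the central fiber $\X_0$ has simple normal crossing support. Classes on $X$ are pulled back to $\X$ without change of notation. A \emph{test configuration} is a model together with K\"ahler classes $\A_i=\alpha_i+[D_i]$, where the $D_i$ are $\R$-divisors supported on $\X_0$. Put $K^{\log}=K_{\X/\PP^1}+\X_{0,\mathrm{red}}-\X_0$. We define the \emph{Ding invariant} by
\begin{equation}
\label{eq:DingInvariant}
\Ding(\X,\A)=\frac{\vol\left(K^{\log}+\sum_i\A_i+c\X_0\right)}{(n+1)\beta^n}-c-\sum_i\frac{\A_i^{n+1}}{(n+1)\alpha_i^n},
\end{equation}
where $\vol$ is the volume of a big class. The right hand side is independent of $c$ for large $c$ (Lemma~\ref{lemma:Volume}). The size of a test configuration is measured by the reduced $J$-norm, as in \cite{Hisamoto,Li}. Namely, restricting a $T\times S^1$-invariant K\"ahler form in $\A_i$ to the fiber over $e^{-t/2}$ gives a metric $\omega_i^t\in\alpha_i$, and
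$$ \|(\X,\A)\|=\inf_{\xi\in\ft}\ \liminf_{t\to\infty}\ \frac1t\sum_i J_i\left(g_{t\xi}^*\omega_i^t\right), $$
where $J_i$ is Aubin's functional. This does not depend on the chosen forms. When $T$ is trivial it is the usual non-Archimedean $J$-functional, an intersection number. We call $(\alpha_i;\beta)$ \emph{uniformly Ding stable} if $\Fut$ vanishes on $\ft$ and there is $\delta>0$ such that $\Ding(\X,\A)\geq\delta\|(\X,\A)\|$ for all test configurations. Our main result is the following.

\begin{theorem}
\label{thm:YTD}
Let $X$ be a compact K\"ahler manifold and $(\alpha_i;\beta)$ a mixed decomposition of $c_1(X)$. The following are equivalent:
\begin{itemize}
\item $(\alpha_i;\beta)$ admits a coupled K\"ahler-Einstein metric.
\item $(\alpha_i;\beta)$ is uniformly Ding stable.
\end{itemize}
In this case the solution is unique up to the action of $G$, and $G$ is reductive.
\end{theorem}

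\begin{remark}
The stability condition is uniform, and we make no claim about its non-uniform version. The proof also uses that exactly one class has a negative sign. The Fano case of \eqref{eq:cKE} corresponds formally to $\beta=0$ and is not part of the statement.
\end{remark}

Already the case $k=1$ is new. Let $\gamma$ be a K\"ahler class and let $s>0$ be such that $\gamma-sc_1(X)$ is K\"ahler. For $\alpha_1=\gamma/s$ and $\beta=\gamma/s-c_1(X)$, the system \eqref{eq:Mixed} becomes a single equation for $\omega=s\omega_1\in\gamma$:
\begin{equation}
\label{eq:Single}
\omega-s\Ric\omega>0,\qquad (\omega-s\Ric\omega)^n=C_s\,\omega^n ,
\end{equation}
where $C_s$ is a cohomological constant. Its first order term in $s$ is the cscK equation. Our second result makes this precise.

\begin{theorem}
\label{thm:cscK}
Let $\gamma$ be a K\"ahler class on a compact K\"ahler manifold $X$.
\begin{enumerate}
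\item[(i)] If each class $\gamma-\sigma c_1(X)$, $0\leq\sigma\leq s$, contains a cscK metric, then \eqref{eq:Single} has a solution in $\gamma$.
\item[(ii)] If $G$ is trivial and $\gamma$ contains a cscK metric, then \eqref{eq:Single} has a unique solution $\omega_s\in\gamma$ for all small $s$, and $\omega_s$ converges smoothly to the cscK metric as $s\to0$.
\item[(iii)] Conversely, if \eqref{eq:Single} has solutions in $\gamma$ for a sequence $s\to0$, and Aubin's functional is bounded along them, then $\gamma$ contains a cscK metric.
\end{enumerate}
\end{theorem}

Part (i) is not perturbative. It comes from an exact formula: the free energy of \eqref{eq:Single} is the average of the K-energies of the classes on the segment. For large $s$ there are also solutions in classes that contain no cscK metric. Write $\alpha(\gamma)$ for Tian's invariant, the supremum of all $a$ such that $\int e^{-a(u-\sup u)}\Omega$ is bounded on the K\"ahler potentials of $\gamma$. It is positive.

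\begin{corollary}
\label{cor:Minimal}
Assume $K_X$ is nef. Then every K\"ahler class $\gamma$ contains a unique solution of \eqref{eq:Single} for each $s>1/\alpha(\gamma)$.
\end{corollary}

This applies, for example, to the K-unstable classes on surfaces of general type found by Ross \cite{Ross}.

Now let $X$ be a toric K\"ahler manifold, not necessarily Fano, and let $\nu_j$ be the primitive generators of the rays of its fan. Let $P_i$ be polytopes of the classes $\alpha_i$ and write
$$ \sum_iP_i=\{p:\langle\nu_j,p\rangle\geq-a_j\},\qquad Q=\{p:\langle\nu_j,p\rangle\geq1-a_j\}. $$
Then $Q$ is a polytope of $\beta$. For convex functions $h_i$ on $P_i$ let
$$ (h_1\square\cdots\square h_k)(p)=\min\Big\{\sum_ih_i(p_i):p_i\in P_i,\ \sum_ip_i=p\Big\}. $$
We write $\av_P$ for the average with respect to Lebesgue measure and $b(P)$ for the barycenter.

\begin{corollary}
\label{cor:Toric}
A mixed decomposition on a toric manifold admits a coupled K\"ahler-Einstein metric if and only if there is $\delta>0$ such that
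\begin{equation}
\label{eq:Toric}
\sum_i\av_{P_i}h_i-\av_Q(h_1\square\cdots\square h_k)\geq\delta\inf_\ell\sum_i\Big(\av_{P_i}(h_i-\ell)-\min_{P_i}(h_i-\ell)\Big)
\end{equation}
for all continuous convex $h_i$, where $\ell$ runs over linear functions. In particular, it is necessary that $\sum_ib(P_i)=b(Q)$.
\end{corollary}

\begin{remark}
If $Q$ is replaced by $\{0\}$, Jensen's inequality shows that the left hand side of \eqref{eq:Toric} is nonnegative for all $h_i$ exactly when $\sum_ib(P_i)=0$. This is the condition in \cite{Hultgren}. At the other end, let $P$ be the polytope of $\gamma$ and let $P^s$ be obtained by moving every facet inwards by lattice distance $s$. For \eqref{eq:Single} the left hand side is $\av_Ph-\av_{P^s}h$. Its derivative at $s=0$ is Donaldson's functional \cite{Donaldson} divided by the volume of $P$.
\end{remark}

\begin{remark}
This answers the question from \cite{Hultgren} mentioned above. It asks how the condition $tb(P_\gamma)+b(P_{c_1(X)-t\gamma})=0$, defined for small $t>0$ on a toric Fano surface, is related to the condition $b(\partial P)=b(P)$ from the cscK problem. The volume and first moments of a polytope with a given smooth fan are homogeneous polynomials in the support numbers, of degrees $n$ and $n+1$. Hence the first expression is a rational function of $t$. For large $t$ this function equals $t\left(b(P)-b(P^{1/t})\right)$, which is the obstruction in Corollary~\ref{cor:Toric}. Its value at $t=\infty$ is a positive multiple of $b(\partial P)-b(P)$.
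\end{remark}

The proofs rest on the observation that \eqref{eq:Mixed} has a Ding functional. Given $\theta_i$-plurisubharmonic functions $u=(u_1,\ldots,u_k)$ of finite energy, let $\varphi_u$ be the bounded $\theta$-plurisubharmonic solution of the Aubin-Yau equation
\begin{equation}
\label{eq:AubinYau}
\frac{(\theta+dd^c\varphi_u)^n}{\beta^n}=e^{\varphi_u-\sum_iu_i}\Omega .
\end{equation}
With $E$ and $E_i$ denoting the Monge-Amp\`ere energies of $\theta$ and $\theta_i$, we put
$$ \D(u)=E(\varphi_u)-\sum_iE_i(u_i). $$
If $\beta$ were zero, $\varphi_u$ would be replaced by the constant $-\log\int e^{-\sum u_i}\Omega$, and $\D$ would be the functional of \cite{HWN}. Theorem~\ref{thm:YTD} is a consequence of the next two statements.

\begin{theorem}
\label{thm:Convexity}
The functional $\D$ is convex along finite energy geodesics. Its minimizers are smooth, and they are exactly the potentials of solutions to \eqref{eq:Mixed}. If solutions exist, they form a single $G$-orbit and $G$ is reductive. Moreover, $T$-invariant solutions then exist, and any two of them differ by some $g_\xi$, $\xi\in\ft$.
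\end{theorem}

\begin{theorem}
\label{thm:Coercivity}
Solvability of \eqref{eq:Mixed} and uniform Ding stability are both equivalent to coercivity of $\D$ in the sense of \eqref{eq:Coercive} below.
\end{theorem}

\begin{remark}
Several ideas are borrowed. The convexity comes from the variation formula of Schumacher \cite{Schumacher}, in the twisted form used by P\u aun \cite{Paun}. It takes over the role that Berndtsson's theorem has in the Fano case. The proof of Theorem~\ref{thm:Coercivity} follows the plan of Berman, Boucksom and Jonsson \cite{BBJ}, together with an argument of Darvas and Rubinstein \cite{DR}. Free energies go back to Berman \cite{Berman}, and \cite{AN} treats the one for \eqref{eq:cKE}.

The closest earlier work is that of Darvas and Zhang \cite{DZ25,DZ26}. They approximate the entropy term of the K-energy by the energy of an Aubin-Yau solution in the same class as $u$, and compute its slope by adding a small multiple of the log discrepancy divisor to a test configuration. Lemmas~\ref{lemma:Variational}, \ref{lemma:Slope} and \ref{lemma:Approximation} have counterparts there. Here the equation is solved in the adjoint class $K_X+\sum_i\alpha_i$. This choice makes the functional independent of reference metrics up to a constant, makes it convex, and gives it \eqref{eq:Mixed} as Euler-Lagrange equation.
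\end{remark}

The paper is arranged as follows. Section~\ref{sec:Convexity} proves Theorem~\ref{thm:Convexity}. In Section~\ref{sec:Slopes} we identify \eqref{eq:DingInvariant} with the slope of $\D$. Section~\ref{sec:Estimates} contains the proofs of Theorem~\ref{thm:Coercivity}, Theorem~\ref{thm:YTD} and Corollary~\ref{cor:Minimal}, and Section~\ref{sec:Toric} that of Corollary~\ref{cor:Toric}. Theorem~\ref{thm:cscK} is proved in Section~\ref{sec:cscK}.

\section{Convexity and uniqueness}
\label{sec:Convexity}
We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric\mu=-dd^c\log\mu$ for a volume form $\mu$. For a K\"ahler form $\frac{\sqrt{-1}}{2\pi}g_{j\bar l}dz^j\wedge d\bar z^l$ we put $\Delta f=g^{j\bar l}f_{j\bar l}$ and $\nabla f=g^{j\bar l}f_{\bar l}\partial_j$.

Let $\MA(\varphi)=(\theta+dd^c\varphi)^n/\beta^n$, let $E$ be its primitive with $E(0)=0$, and let $\E^1(\theta)$ be the space of $\theta$-plurisubharmonic ($\theta$-psh) functions with $E>-\infty$. For a probability measure $\mu$ put
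$$ E^*(\mu)=\sup_{\varphi\in\E^1(\theta)}\Big(E(\varphi)-\int\varphi\,\mu\Big)\geq0,\qquad \Ent(\mu)=\int\log\frac{\mu}{\Omega}\,\mu . $$
The corresponding objects for $\theta_i$ carry an index $i$. Let $\E=\prod_i\E^1(\theta_i)$, let $\E^T$ be its $T$-invariant part, and write $\bar u=\sum_iu_i$. A subset of $\E$ is called \emph{bounded} if $\sup u_i\leq C$ and $E_i(u_i)\geq-C$ on it.

A path $\varphi_t$ is a \emph{subgeodesic} if $\Phi(x,\tau)=\varphi_t(x)$, where $t=-\log|\tau|^2$, is $\theta$-psh in all variables. For a smooth path of K\"ahler potentials this means $\ddot\varphi-|\nabla\dot\varphi|^2\geq0$. Paths in $\E$ are treated componentwise. We will use the following known facts, each valid for any K\"ahler form.

\begin{itemize}
\item[(P1)] $E$ is increasing, concave, upper semicontinuous in $L^1$, continuous along decreasing sequences, and convex along subgeodesics. The sets $\{\sup\varphi\leq C,\ E(\varphi)\geq-C\}$ are compact in $L^1$, and on them $\varphi\mapsto e^{-\varphi}$ is continuous into every $L^p$, $p<\infty$. Functions in $\E^1(\theta)$ have zero Lelong numbers \cite{BBGZ,BBEGZ}.
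\item[(P2)] If $\mu$ has a density in $L^p$, $p>1$, then the supremum defining $E^*(\mu)$ is attained exactly at the solutions of $\MA(\varphi)=\mu$. These are unique up to constants, and their oscillation is bounded in terms of the $L^p$-norm. For a positive $f\in L^p$, the equation $\MA(\varphi)=e^\varphi f\Omega$ has a unique bounded solution, which is smooth if $f$ is \cite{Kolodziej,EGZ,BBGZ}.
\item[(P3)] For each $b>0$ there is $C$ such that $\log\int e^{-b\varphi}\Omega\leq C(1+|E(\varphi)|)$ for all $\varphi\leq0$ in $\E^1(\theta)$ \cite{BB,DGL}.
\item[(P4)] Any two points of $\E^1(\theta)$ are joined by a finite energy geodesic, the envelope of the subgeodesics whose boundary values lie below them. It has constant speed for the metric $d_1$, and $E$ is affine along it. Convergence in $d_1$ means convergence in $L^1$ together with convergence of $E$. On $\{E=0\}$, the quantities $1+d_1(0,\varphi)$ and $1+\sup\varphi$ are comparable, and $G$ acts by isometries \cite{Darvas,DR}.
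\end{itemize}

By (P1) and (P2), $\varphi_u$ is well defined for $u\in\E$. Put
$$ \mu_u=\MA(\varphi_u),\qquad L(u)=E(\varphi_u),\qquad F(\mu)=\Ent(\mu)+E^*(\mu)-\sum_iE_i^*(\mu). $$
If $u$ consists of smooth K\"ahler potentials, then $\omega_i=\theta_i+dd^cu_i$ and $\eta=\theta+dd^c\varphi_u$ satisfy
\begin{equation}
\label{eq:Twisted}
\Ric\eta=\sum_i\omega_i-\eta .
\end{equation}
Consequently \eqref{eq:Mixed} is equivalent to
\begin{equation}
\label{eq:System}
\MA_1(u_1)=\ldots=\MA_k(u_k)=\mu_u .
\end{equation}

\begin{lemma}
\label{lemma:Variational}
Let $u\in\E$, let $\psi$ be bounded and $\theta$-psh, and let $\mu$ be a probability measure with density in $L^p$, $p>1$. Then
\begin{equation}
\label{eq:Sandwich}
E(\psi)-\log\int e^{\psi-\bar u}\Omega\ \leq\ L(u)\ \leq\ \Ent(\mu)+E^*(\mu)+\int\bar u\,\mu ,
\end{equation}
with equality for $\psi=\varphi_u$ and $\mu=\mu_u$. The functional $L$ is increasing, satisfies $L(u+c)=L(u)+\sum_ic_i$ for $c\in\R^k$, and is $L^1$-continuous on bounded subsets of $\E$.
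\end{lemma}
\begin{proof}
Jensen's inequality gives
\begin{equation}
\label{eq:Jensen}
\int f\mu\leq\Ent(\mu)+\log\int e^f\Omega .
\end{equation}
Taking $f=\psi-\bar u$ shows that the left member of \eqref{eq:Sandwich} is at most the right member. For $\psi=\varphi_u$ and $\mu=\mu_u$ both are equal to $E(\varphi_u)$. This proves \eqref{eq:Sandwich}. Thus $L$ is both a supremum and an infimum of functionals which, by (P1), have the three stated properties.
\end{proof}

Put $N_i(u_i,\mu)=E_i^*(\mu)-E_i(u_i)+\int u_i\,\mu$. By (P2) this is nonnegative, and it vanishes exactly when $\MA_i(u_i)=\mu$. Lemma~\ref{lemma:Variational} gives
\begin{equation}
\label{eq:FreeEnergy}
\D(u)\leq F(\mu)+\sum_iN_i(u_i,\mu),\qquad\text{with equality for }\mu=\mu_u .
\end{equation}

\begin{lemma}
\label{lemma:Regularity}
A minimizer of $\D$ on $\E$, or on $\E^T$, solves \eqref{eq:System}. Every solution of \eqref{eq:System} in $\E$ consists of smooth K\"ahler potentials, and the solutions in a bounded subset of $\E$ are bounded in every $C^l$.
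\end{lemma}
\begin{proof}
Let $u$ be a minimizer and solve $\MA_i(u_i')=\mu_u$. If $u$ is $T$-invariant, then so is $u'$, by uniqueness. By \eqref{eq:FreeEnergy},
$$ \D(u')\leq F(\mu_u)=\D(u)-\sum_iN_i(u_i,\mu_u). $$
Hence each $N_i$ vanishes and \eqref{eq:System} holds.

Now let $u$ range over the solutions in a bounded set. Since $\int e^{\varphi_u-\bar u}\Omega=1$, the bounds on $\sup\bar u$ and $\int e^{-\bar u}\Omega$ give a two-sided bound on $\sup\varphi_u$. The density of $\mu_u$ is therefore bounded in $L^2$. By (P2), $\varphi_u$ and all $u_i$ are uniformly bounded.

We now apply \cite[Theorem 10.1]{BBEGZ}. It states that if a Monge-Amp\`ere equation has density $e^{\psi^+-\psi^-}$, with $\psi^\pm$ quasi-psh, then the Laplacian of its bounded solution is at most $Ae^{-\psi^-}$. The constant $A$ depends only on lower bounds for $dd^c\psi^\pm$ and upper bounds for $\psi^+$ and $\|e^{-\psi^-}\|_{L^2}$. With $\psi^+=\varphi_u$ and $\psi^-=\bar u$, this bounds the Laplacians of $\varphi_u$ and $u_i$. The density of $\mu_u$ is then bounded below and bounded in $C^1$. The estimate of \cite{Wang} gives bounds in $C^{2,a}$ for some $a>0$, and Schauder estimates give the higher derivatives.
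\end{proof}

\subsection{Convexity}
The following is the formula of \cite{Schumacher,Paun}, written in a form adapted to \eqref{eq:Mixed}. We let $\nabla,\Delta$ refer to $\eta$ and $\nabla_i,\Delta_i$ to $\omega_i$.

\begin{lemma}
\label{lemma:Identity}
Let $u_t$ be a smooth path of tuples of K\"ahler potentials. Put $\varphi_t=\varphi_{u_t}$, $\xi=\nabla\dot\varphi$ and $c=\ddot\varphi-|\xi|_\eta^2$. Then
\begin{equation}
\label{eq:Identity}
c-\Delta c=|\bar\partial\xi|_\eta^2+\sum_i|\xi-\nabla_i\dot u_i|^2_{\omega_i}+\sum_i\left(\ddot u_i-|\nabla_i\dot u_i|^2_{\omega_i}\right).
\end{equation}
In particular, if $u_t$ is a subgeodesic, then so is $\varphi_t$.
\end{lemma}
\begin{proof}
The path $\varphi_t$ is smooth by the implicit function theorem, as $\Delta-1$ is invertible. Differentiating the logarithm of \eqref{eq:AubinYau} twice gives
$$ \Delta\dot\varphi=\dot\varphi-\sum_i\dot u_i,\qquad \Delta\ddot\varphi-|\partial\bar\partial\dot\varphi|^2_\eta=\ddot\varphi-\sum_i\ddot u_i . $$
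Insert the first identity and \eqref{eq:Twisted} in the Bochner formula:
\begin{align*}
\Delta|\xi|^2_\eta&=|\partial\bar\partial\dot\varphi|^2_\eta+|\bar\partial\xi|^2_\eta+2\Re\xi(\Delta\dot\varphi)+\Ric_\eta(\xi,\bar\xi)\\
&=|\partial\bar\partial\dot\varphi|^2_\eta+|\bar\partial\xi|^2_\eta+|\xi|^2_\eta+\sum_i\left(|\xi|^2_{\omega_i}-2\Re\xi(\dot u_i)\right).
\end{align*}
Subtracting this from the second identity and completing the squares gives \eqref{eq:Identity}. For a subgeodesic the right hand side of \eqref{eq:Identity} is nonnegative, so $c\geq0$ by the maximum principle.
\end{proof}

\begin{lemma}
\label{lemma:Convex}
The functional $L$ is convex along subgeodesics in $\E$, and $\D$ is convex along geodesics. Every solution of \eqref{eq:System} minimizes $\D$ on $\E$.
\end{lemma}
\begin{proof}
For smooth subgeodesics of K\"ahler potentials, convexity of $L$ follows from Lemma~\ref{lemma:Identity} and (P1). Let $u_t$ be a general subgeodesic and $a<b$. Choose smooth K\"ahler potentials $v_a\geq u_a$ and $v_b\geq u_b$. The geodesic $v_t$ joining them lies above $u_t$, and it is a uniform limit of smooth subgeodesics with the same endpoints \cite{Chen}. Hence
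$$ L(u_t)\leq L(v_t)\leq\frac{b-t}{b-a}L(v_a)+\frac{t-a}{b-a}L(v_b). $$
Let $v_a$ and $v_b$ decrease to $u_a$ and $u_b$. This proves convexity of $L$, and that of $\D$ follows from (P4).

Let $u$ solve \eqref{eq:System} and let $u_t$, $0\leq t\leq1$, be the geodesic from $u$ to a tuple of smooth potentials. Then $|u_t-u|\leq Ct$. Using \eqref{eq:Sandwich} with $\psi=\varphi_u$, and the concavity of $E_i$, we get
$$ \D(u_t)-\D(u)\geq-\log\int e^{-(\bar u_t-\bar u)}\mu_u-\int(\bar u_t-\bar u)\,\mu_u\geq-Ct^2 . $$
By convexity $\D(u_t)\geq\D(u)$ for all $t$. Decreasing approximation extends this to any endpoint in $\E$.
\end{proof}

\subsection{Uniqueness}
Fix a solution $u$. The linearization of \eqref{eq:System} at $u$ is the system
\begin{equation}
\label{eq:Linear}
\Delta_1v_1=\ldots=\Delta_kv_k=\Delta f=f-\sum_iv_i ,
\end{equation}
where the variation $f$ of $\varphi_u$ is determined by $v$ through the last equation.

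\begin{lemma}
\label{lemma:Kernel}
If real functions solve \eqref{eq:Linear}, then $\nabla_1v_1=\ldots=\nabla_kv_k=\nabla f$ and this vector field is holomorphic. Conversely, every vector field in the Lie algebra of $G$ has complex valued potentials $v_i,f$ solving \eqref{eq:Linear}.
\end{lemma}
\begin{proof}
Consider $u_t=u+tv$ and $\mu_t=\mu_{u_t}$. Since $\mu_t$ has mass one, $\frac d{dt}L(u_t)=\int\dot\varphi\,\mu_t=\int\bar v\,\mu_t$. At $t=0$ this gives
$$ \frac{d^2}{dt^2}L(u_t)=\sum_i\int v_i\,\Delta f\,\mu_u=-\sum_i\int|\nabla_iv_i|^2_{\omega_i}\,\mu_u , $$
where we used \eqref{eq:Linear} and \eqref{eq:System}. The same second derivative is equal to $\int c\,\mu_u$, with $c$ as in Lemma~\ref{lemma:Identity}. Integrating \eqref{eq:Identity}, with $\xi=\nabla f$, we find
$$ \int\Big(|\bar\partial\xi|^2_\eta+\sum_i|\xi-\nabla_iv_i|^2_{\omega_i}\Big)\mu_u=0 . $$

Conversely, let $\xi=\nabla_iv_i=\nabla f$ be holomorphic. All Laplacians in \eqref{eq:Linear} are equal to $\div_{\mu_u}\xi$. The identity $\partial_{\bar l}\div_{\mu_u}\xi=-R_{j\bar l}\xi^j$ and \eqref{eq:Twisted} show that this function differs from $f-\sum_iv_i$ by a constant. The constant can be absorbed in $f$.
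\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Convexity}]
The statements about convexity and minimizers are Lemmas~\ref{lemma:Regularity} and~\ref{lemma:Convex}. The geodesic between two solutions consists of minimizers. It stays in a bounded subset of $\E$, so by Lemma~\ref{lemma:Regularity} it is continuous in $C^\infty$. The set of solutions is therefore connected, and it suffices to show that each $G$-orbit is open in it.

The map $u\mapsto(\log(\MA_i(u_i)/\mu_u))_i$ from $C^{2,a}$ to $C^{0,a}$ is smooth near a solution. Its derivative is a compact perturbation of $(\Delta_i)$, hence Fredholm, and its kernel $\mathcal K$ is given by \eqref{eq:Linear}. By the implicit function theorem, the nearby solutions lie on a finite dimensional manifold with tangent space $\mathcal K$. Pulling back by $G$ and adding constants gives a smooth family of solutions. Its tangent vectors fill $\mathcal K$, because the vector field $\xi$ that Lemma~\ref{lemma:Kernel} attaches to $v\in\mathcal K$ satisfies $\mathcal L_{\Re\xi}\,\omega_i=dd^cv_i$. Thus the family contains all nearby solutions.

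The same argument applies to $T$-invariant solutions and $T$-invariant functions. In that case $\Im\xi$ is a Killing field that commutes with $T$. Together with $T$ it generates a group whose closure is a compact torus in $G$. By maximality $\xi\in\ft$. Hence any two $T$-invariant solutions differ by some $g_\xi$.

Finally, let $K\subset G$ be the identity component of the stabilizer of a solution. It is compact. Since \eqref{eq:Linear} has real coefficients, Lemma~\ref{lemma:Kernel} applies to the real and imaginary parts of the potentials of any vector field in the Lie algebra of $G$. So this Lie algebra is the complex span of that of $K$. It follows that $G$ is reductive and that $K$ is a maximal compact subgroup. Some conjugate of $K$ contains $T$, and the corresponding solution is $T$-invariant.
\end{proof}

\section{Coercivity and stability}
\label{sec:Stability}
For $\xi\in\ft$, let $v_i$ and $f$ be its normalized potentials, as in the introduction. Put $\rho_{i,\xi}=\int_0^1v_i\circ g_{t\xi}\,dt$ and define $\rho_\xi$ from $f$ in the same way. Then $g_\xi^*\theta_i=\theta_i+dd^c\rho_{i,\xi}$, and the action
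$$ (g_\xi\cdot u)_i=u_i\circ g_\xi+\rho_{i,\xi} $$
preserves each $E_i$. Integrating the definition of $\Fut$ along the flow gives $g_\xi^*\Omega=e^{\rho_\xi-\sum\rho_{i,\xi}+\Fut(\xi)}\Omega$. Pulling back \eqref{eq:AubinYau}, we obtain
\begin{equation}
\label{eq:Character}
\D(g_\xi\cdot u)=\D(u)+\Fut(\xi).
\end{equation}
Let
$$ J(u)=\sum_i\left(\sup u_i-E_i(u_i)\right),\qquad J_T(u)=\inf_{\xi\in\ft}J(g_\xi\cdot u). $$
The functional $J$ differs from the sum of Aubin's functionals by a bounded amount. Since the maximum points of $v_i$ are fixed by the flow, $\sup\rho_{i,\xi}=\max v_i$. Hence, for any norm on $\ft$,
\begin{equation}
\label{eq:Twist}
|J(g_\xi\cdot u)-J(u)|\leq C|\xi|,\qquad J(g_\xi\cdot0)\geq C^{-1}|\xi| .
\end{equation}
We say that $\D$ is \emph{coercive} if there are $\delta,C>0$ such that
\begin{equation}
\label{eq:Coercive}
\D\geq\delta J_T-C\quad\text{on }\E^T .
\end{equation}
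By \eqref{eq:Character} this implies $\Fut=0$. By decreasing approximation, it is enough to check \eqref{eq:Coercive} on smooth K\"ahler potentials.

\subsection{Slopes along test configurations}
\label{sec:Slopes}
A \emph{ray} is a subgeodesic defined for all large $t$. We denote slopes at infinity by a prime, for example $L'(u)=\lim L(u_t)/t$. The slopes of $L$, $E$ and $E_i$ exist by convexity. For a ray in $\E^T$ we put
$$ \|u\|=\inf_{\xi\in\ft}\ \liminf_{t\to\infty}\ \frac1tJ(g_{t\xi}\cdot u_t). $$

Let $\X$ be a model. For each component $Y$ of $\X_0$, fix a $T\times S^1$-invariant norm $|s_Y|$ of its defining section. If $D=\sum a_YY$, put $\psi_D=\sum a_Y\log|s_Y|^2$. Then $dd^c\psi_D=[D]-\Theta_D$ with $\Theta_D$ smooth. A locally bounded ray $\Phi$, viewed as a function on $\X$ outside $\X_0$, has \emph{type at most $D$} if $\Phi+\psi_D$ is bounded above near $\X_0$. It has \emph{type $D$} if this function is bounded. For example, $ct$ has type $c\X_0$.

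\begin{lemma}
\label{lemma:Volume}
Assume $D+c_0\X_0$ is effective. For every $c>c_0$, the number
$$ e_\beta(D):=\frac{\vol(\beta+D+c\X_0)}{(n+1)\beta^n}-c $$
is the maximum of $E'$ over all rays of type at most $D$. A ray of type $D$, if there is one, attains the maximum, and in that case $\beta+D+c\X_0$ is nef. The same holds for each $\alpha_i$.
\end{lemma}
\begin{proof}
Write $D_c=D+c\X_0$. The class $\beta+D_c$ is big. Its volume is the largest non-pluripolar mass of a positive current in it, and this is attained by currents with minimal singularities \cite{BEGZ}.

Let $W$ be an $S^1$-invariant $(\theta+\Theta_{D_c})$-psh function on $\X$ that is locally bounded outside $\X_0$. Then $\Psi=W-\psi_{D_c}$ is a subgeodesic on all of $\R$, and it is bounded as $t\to-\infty$. The fiber integral of $(\theta+dd^c\Psi)^{n+1}$ is $(n+1)\beta^n\,dd^cE(\Psi)$. Integrating over $\C^*$ shows that the non-pluripolar mass of $W$ is $(n+1)\beta^nE'(\Psi)$.

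First take for $W$ the envelope of all nonpositive $(\theta+\Theta_{D_c})$-psh functions. It has minimal singularities and lies above $\psi_{D_c}-C$. So $\Psi-ct$ is a ray of type at most $D$ with slope $e_\beta(D)$.

Next let $\Phi$ be any ray of type at most $D$. Replacing it by $\max(\Phi,-c_0t)$ preserves this property and does not decrease $E'$. Choose $C$ so that $\Phi+ct-C<0$ near some time $t_1$. Let $\Psi=\max(\Phi+ct-C,0)$ for $t\geq t_1$ and $\Psi=0$ for $t\leq t_1$. Then $\Psi=\Phi+ct-C$ for large $t$. The function $W=\Psi+\psi_{D_c}$ is bounded above and extends to a $(\theta+\Theta_{D_c})$-psh function on $\X$. This gives $E'(\Phi)\leq e_\beta(D)$. If $\Phi$ has type $D$, then $W$ is bounded. So equality holds, and the class is nef by \cite{Demailly}.
\end{proof}

In particular, $e_\beta$ is increasing and $e_\beta(D+a\X_0)=e_\beta(D)+a$. Hence it is Lipschitz in $D$. Put
$$ R=K_{\X/X\times\PP^1}+\X_{0,\mathrm{red}}-\X_0,\qquad B=R+\sum_iD_i . $$
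Then $K^{\log}+\sum_i\A_i=\beta+[B]$, and \eqref{eq:DingInvariant} reads $\Ding(\X,\A)=e_\beta(B)-\sum_ie_{\alpha_i}(D_i)$. Invariant K\"ahler forms in the classes $\A_i$ give smooth rays $u_i$ of type $D_i$, and $\|(\X,\A)\|=\|u\|$.

\begin{lemma}
\label{lemma:Slope}
Let $u$ be a ray in $\E^T$ whose components have types $D_i$ on some model. Then
$$ \D'(u)=e_\beta(B)-\sum_ie_{\alpha_i}(D_i). $$
If $(\alpha_i;\beta)$ is uniformly Ding stable with constant $\delta$, then $\D'(u)\geq\delta\|u\|$.
\end{lemma}
\begin{proof}
Adding multiples of $t$ to the $u_i$ changes neither statement. By Lemma~\ref{lemma:Volume} we may thus assume the classes $\alpha_i+D_i$ are nef. Since $\X$ is an iterated blowup, it carries a test configuration, with ray $w$ say. The types of $(1-\epsilon)u+\epsilon w$ define a test configuration, and this ray differs from $u$ by at most $C\epsilon(1+t)$. All quantities in the lemma then change by $O(\epsilon)$. It therefore suffices to prove $L'(u)=e_\beta(B)$ for the smooth ray of a test configuration.

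Let $dV$ be a volume form on $\X$ and put $\kappa=\prod_Y|s_Y|^{-2}dV$. By the definition of $R$, the measures
\begin{equation}
\label{eq:LogVolume}
e^{-\psi_R}\,\Omega\wedge dt\wedge d\arg\tau\qquad\text{and}\qquad\kappa
\end{equation}
are comparable near $\X_0$.

\paragraph{Step 1: $L'(u)\geq e_\beta(B)$.} Let $\psi_t$ be a ray of type at most $B$ with slope $e_\beta(B)$. Then $e^{\psi_t-\bar u_t}\leq Ce^{-\psi_R}$. In local coordinates where $\tau$ is a monomial, one sees that $\kappa(\{1\leq t\leq N\})=O(N^{n+1})$. By \eqref{eq:LogVolume}, $\int e^{\psi_t-\bar u_t}\Omega\leq Ct^n$ along a sequence $t\to\infty$. The claim follows from \eqref{eq:Sandwich}.

\paragraph{Step 2: $L'(u)\leq e_\beta(B)$.} By Lemma~\ref{lemma:Identity}, $\varphi_t=\varphi_{u_t}$ defines a smooth ray $\Phi$. By Lemma~\ref{lemma:Volume} it is enough to show that $W=\Phi+\psi_B$ is bounded above near $\X_0$. Jensen's inequality and $\int e^{\varphi_t-\bar u_t}\Omega=1$ give $\int\varphi_t\Omega\leq\int\bar u_t\Omega$, so $\sup\varphi_t\leq C(1+t)$. Thus $W+C\log|\tau|^2$ extends to a quasi-psh function near $\X_0$. By Siu's decomposition,
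$$ W=W_0+\sum_Y\lambda_Y\log|s_Y|^2 , $$
where $\lambda_Y\in\R$ and $W_0$ is quasi-psh with zero generic Lelong number along each $Y$. We must show that $\lambda_Y\geq0$.

The normalization of $\varphi_t$ and \eqref{eq:LogVolume} show that $e^W|\tau|^{2\epsilon}\kappa$ has finite mass near $\X_0$, for every $\epsilon>0$. Take a point of $Y$ that lies on no other component and where $W_0$ has Lelong number zero. Let $z$ be a local equation of $Y$ and let $b$ be the multiplicity of $Y$ in $\X_0$. Then $e^{W_0}|z|^{2(\lambda_Y+\epsilon b-1)}$ is integrable near the point. By Skoda's theorem, so is every power of $e^{-W_0}$. H\"older's inequality now shows that $|z|^{2q(\lambda_Y+\epsilon b-1)}$ is locally integrable for all $0<q<1$. Letting $q\to1$ and $\epsilon\to0$ gives $\lambda_Y\geq0$.
\end{proof}

\subsection{Estimates}
\label{sec:Estimates}
The next lemma allows us to replace a general ray by one that comes from a model.

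\begin{lemma}
\label{lemma:Approximation}
Let $u_t$, $t>0$, be a ray in $\E^T$ with $\sup u_{i,t}\leq C(1+t)$ and $E_i(u_{i,t})\geq-C(1+t)$. For every $\epsilon>0$ there is a ray $v$ in $\E^T$, whose components have types $D_i$ on some model, such that each $v_i-u_i$ is bounded below and $L'(v)\leq L'(u)+\epsilon$.
\end{lemma}
\begin{proof}
After subtracting $C(1+t)$ we may assume $u_{i,t}\leq0$. Then $u_i$ defines a $\theta_i$-psh function $U_i$ on $X\times\{|\tau|<1\}$.

\paragraph{Step 1: an entropy bound.} Let $\mu_t=\mu_{u_t}$. By Lemma~\ref{lemma:Variational},
$$ \Ent(\mu_t)+\int\bar u_t\,\mu_t\leq L(u_t)\leq L(0). $$
On the other hand, \eqref{eq:Jensen} and (P3) give $-2k\int u_{i,t}\,\mu_t\leq\Ent(\mu_t)+C(1+t)$ for each $i$. Combining these inequalities,
\begin{equation}
\label{eq:Entropy}
\Ent(\mu_t)+\sum_i\int|u_{i,t}|\,\mu_t\leq C(1+t).
\end{equation}

\paragraph{Step 2: regularization.} The slices of $U_i$ have zero Lelong numbers for $\tau\neq0$, and hence so does $U_i$. The multiplier ideal $\mathcal J(mU_i)$ is therefore trivial outside $X\times\{0\}$. It is also $T\times S^1$-invariant. We use Demailly's regularization \cite[Section 3]{Demailly}, which glues local Bergman kernels and applies on the relatively compact set $X\times\{|\tau|<1/2\}$. It gives numbers $\epsilon_m\to0$ and functions $V_i$, depending on $m$, such that
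$$ V_i\geq U_i-O(1),\qquad \theta_i+dd^cV_i\geq-\epsilon_m(\theta_i+dd^c|\tau|^2), $$
and locally $V_i=\frac1m\log\sum_l|f_l|^2+O(1)$, where the $f_l$ generate $\mathcal J(mU_i)$. Averaging over $T\times S^1$ preserves these properties. Put
$$ v_i=\frac{V_i+\epsilon_m|\tau|^2}{1+\epsilon_m}. $$
This is a ray, and $v_i\geq u_i-O(1)$ because $U_i\leq0$. An equivariant principalization of the $k$ ideals is a model on which each $v_i$ has a type.

\paragraph{Step 3: the slope.} The function $e^{m(V_i-U_i)}$ is locally integrable. Hence there is a sequence $t\to\infty$ along which $\int e^{m(V_{i,t}-u_{i,t})}\Omega\leq e^t$ for all $i$. For these $t$, \eqref{eq:Jensen} and \eqref{eq:Entropy} give $\int(V_{i,t}-u_{i,t})\mu_t\leq C(1+t)/m$. Use $\mu_t$ in the upper bound \eqref{eq:Sandwich} for $L(v_t)$, and apply \eqref{eq:Entropy} once more:
$$ L(v_t)-L(u_t)\leq\sum_i\int(v_{i,t}-u_{i,t})\,\mu_t\leq C\left(\frac1m+\epsilon_m\right)t+O(1). $$
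The constant $C$ does not depend on $m$. The lemma follows by taking $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coercivity}]
\mbox{}
\paragraph{Step 1: coercivity implies solvability.} We have $\Fut=0$. Acting by suitable $g_\xi$ and adding constants, we can therefore move a minimizing sequence in $\E^T$ into a bounded set. On such a set $\D$ is lower semicontinuous, by (P1) and Lemma~\ref{lemma:Variational}. So a minimizer exists, and Lemma~\ref{lemma:Regularity} applies.

\paragraph{Step 2: coercivity implies stability.} Let $u$ be the ray of a test configuration. For $t\geq1$ choose $\xi_t\in\ft$ with $J(g_{t\xi_t}\cdot u_t)\leq J_T(u_t)+1$. Since $|u_t|\leq Ct$, the second inequality in \eqref{eq:Twist} shows that $\xi_t$ is bounded. Let $\xi_t\to\xi$ along a sequence $t\to\infty$. The first inequality in \eqref{eq:Twist} gives $J_T(u_t)\geq J(g_{t\xi}\cdot u_t)-o(t)$ along this sequence. By Lemma~\ref{lemma:Slope} and \eqref{eq:Coercive},
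$$ \Ding(\X,\A)=\D'(u)\geq\delta\|(\X,\A)\| . $$

\paragraph{Step 3: destabilizing geodesics.} In the remaining steps we assume solvability or stability. In both cases $\Fut=0$, in the first by \eqref{eq:Character} and Lemma~\ref{lemma:Convex}. Suppose $\D$ is not coercive. Work in the part of $\E^T$ where all $E_i$ vanish, with the metric $d=\sum_id_1$. Fix a smooth base point $u^0$ and put $d_T(u)=\inf_\xi d(u^0,g_\xi\cdot u)$. By (P4), $d_T$ is $1$-Lipschitz and $1+d_T$ is comparable to $1+J_T$.

There are $w^j$ with $\D(w^j)\leq\D(u^0)+d_T(w^j)/j-j$. We may assume $t_j:=d(u^0,w^j)\leq d_T(w^j)+1/j$. Since $\D$ is bounded on bounded sets, $t_j\to\infty$. Let $u^j_t$, $0\leq t\leq t_j$, be the geodesic from $u^0$ to $w^j$. Then
\begin{equation}
\label{eq:Destabilizing}
L(u^j_t)=\D(u^j_t)\leq\D(u^0)+\frac tj,\qquad d_T(u_t^j)\geq t-\frac1j,\qquad u^j_t\leq u^0+Ct .
\end{equation}
The first inequality is Lemma~\ref{lemma:Convex}, and the second holds because $d_T$ is $1$-Lipschitz. The third follows from convexity of $t\mapsto u_t^j(x)$ and the bound $\sup w^j_i\leq C(1+t_j)$.

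\paragraph{Step 4: solvability implies coercivity.} Let $u^0$ be a $T$-invariant solution, and let $w$ be an $L^1$-limit point of $u^j_t$ at $t=1$. Then $L(w)\leq\D(u^0)=\min\D$ and $E_i(w_i)\geq0$. It follows that $w$ is a minimizer and that $E_i(w_i)=0$. By (P4) the convergence holds in $d$, so $d_T(w)\geq1$. This contradicts the last statement of Theorem~\ref{thm:Convexity}.

\paragraph{Step 5: stability implies coercivity.} The functions $u^j_i$ are locally bounded above and satisfy $\sup_Xu^j_{i,t}\geq0$. Hence a subsequence converges in $L^1_{\mathrm{loc}}$ to a $T$-invariant ray $u$.

We claim that $u^j_t\to u_t$ in $L^1$ for every $t>0$. Indeed, any limit point of $u^j_{i,t}$ lies below $u_{i,t}$. It also has the same integral, because the convex functions $t\mapsto\int u^j_{i,t}\Omega$ converge pointwise. The claim, (P1), Lemma~\ref{lemma:Variational} and \eqref{eq:Destabilizing} give
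$$ E_i(u_{i,t})\geq0,\qquad L(u_t)\leq\D(u^0),\qquad u_t\leq u^0+Ct . $$
The supremum is $L^1$-continuous on $\theta_i$-psh functions, and $E_i(u^j_{i,t})=0$. So \eqref{eq:Destabilizing} also gives constants $a,C>0$ such that
\begin{equation}
\label{eq:Nontrivial}
\sum_i\sup\,(g_\xi\cdot u_t)_i=\lim_jJ(g_\xi\cdot u_t^j)\geq at-C\qquad\text{for all }\xi\in\ft,\ t>0 .
\end{equation}

Let $v$ be the ray given by Lemma~\ref{lemma:Approximation}, and put $e=\sum_iE_i'(v_i)$. Since $v\geq u-O(1)$, we have $e\geq0$, and \eqref{eq:Nontrivial} gives $\|v\|\geq a-e$. By Lemma~\ref{lemma:Slope},
$$ 0\leq\delta\|v\|\leq L'(v)-e\leq\epsilon-e . $$
Hence $e\leq\epsilon$ and $\delta(a-\epsilon)\leq\epsilon$. This is impossible for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:YTD}]
Combine Theorems~\ref{thm:Convexity} and~\ref{thm:Coercivity}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Minimal}]
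The class $\beta=\gamma/s-c_1(X)$ is K\"ahler for all $s>0$. If $s>1/\alpha(\gamma)$, then $\int e^{-u}\Omega$ is bounded on the potentials of $\gamma/s$ with $\sup u=0$. Taking $\psi=0$ in \eqref{eq:Sandwich} gives $\D\geq J-C$, so a solution exists. By \eqref{eq:Character} and \eqref{eq:Twist}, the same inequality forces $T$ to be trivial. The connected reductive group $G$ is then trivial, and the solution is unique.
\end{proof}

\subsection{Toric test configurations and proof of Corollary~\ref{cor:Toric}}
\label{sec:Toric}
\begin{proof}[Proof of Corollary~\ref{cor:Toric}]
Here $T$ is the compact torus of $X$, and all models are toric. We use the standard dictionary \cite{Donaldson,Hisamoto}. An invariant potential for $\theta_i$ corresponds to its Legendre transform on $P_i$. Up to bounded errors, $-E_i(u_i)$ is the average of this transform and $-\sup u_i$ is its minimum. The action of $g_\xi$ adds the same linear function to all the transforms, up to constants.

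A tuple of rays has types $D_i$ on some model exactly when the transforms are $th_i+O(1)$, with $h_i$ convex and piecewise affine with rational slopes. The polytope of $\alpha_i+D_i+c\X_0$ is then
$$ \{(p,y):p\in P_i,\ 0\leq y\leq c-h_i(p)\}. $$
It follows that $e_{\alpha_i}(D_i)=-\av_{P_i}h_i$, and that $\|u\|$ is the infimum in \eqref{eq:Toric}.

The Minkowski sum of these polytopes is the region over $\sum_iP_i$ between $0$ and $kc-h_1\square\cdots\square h_k$. Since $-K_\X$ is the sum of all invariant prime divisors, $-K^{\log}$ is the sum of those that dominate $\PP^1$. Adding $K^{\log}$ therefore replaces each inequality $\langle\nu_j,p\rangle\geq-a_j$ by $\langle\nu_j,p\rangle\geq1-a_j$, and leaves the other inequalities unchanged. The volume of a big toric class on $\X$ is $(n+1)!$ times the volume of its polytope. Hence
$$ e_\beta(B)=-\av_Q(h_1\square\cdots\square h_k). $$
By Lemma~\ref{lemma:Slope}, the left hand side of \eqref{eq:Toric} is $\D'(u)$. For $h_1=\ldots=h_k=\ell$ rational and linear, comparison with \eqref{eq:Character} shows that $\Fut=0$ if and only if $\sum_ib(P_i)=b(Q)$. This condition follows from \eqref{eq:Toric} applied to $\pm\ell$. Thus uniform Ding stability is equivalent to \eqref{eq:Toric} for piecewise affine $h_i$ with rational slopes. Such functions are uniformly dense among continuous convex functions, and the corollary follows from Theorem~\ref{thm:YTD}.
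\end{proof}

\section{Constant scalar curvature and proof of Theorem~\ref{thm:cscK}}
\label{sec:cscK}
By Yau's theorem, the K-energy in the class of a K\"ahler form $\omega$ can be regarded as a function of smooth probability volume forms $\mu$. Write $E^*_\omega$ for the energy of measures defined by $\omega$. Boucksom and Jonsson observed that the Chen-Tian formula for the K-energy can be written, up to an additive constant, as
\begin{equation}
\label{eq:KEnergy}
M_\omega(\mu)=\Ent(\mu)+\frac d{d\sigma}\Big|_{\sigma=0}E^*_{\omega-\sigma\Ric\Omega}(\mu).
\end{equation}
They also proved \cite[Theorem B and Sections 3--4]{BJ23} that for $\omega,\omega'$ on a compact segment of K\"ahler forms there are $C,a>0$ such that
\begin{equation}
\label{eq:Holder}
1+E^*_{\omega'}\leq C(1+E^*_\omega),\qquad |M_\omega-M_{\omega'}|\leq C\|\omega-\omega'\|_{C^0}^a\,(1+E^*_\omega).
\end{equation}
Recall that $E^*_\omega(\mu)$ is comparable to Aubin's functional of the metric with volume form $\mu$.

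Let $k=1$ and $\theta^\sigma=\theta_1-\sigma\Ric\Omega=(1-\sigma)\theta_1+\sigma\theta$. For smooth $\mu$, the function $\sigma\mapsto E^*_{\theta^\sigma}(\mu)$ is smooth. Integrating \eqref{eq:KEnergy} gives the formula announced in the introduction:
\begin{equation}
\label{eq:Average}
F(\mu)=\Ent(\mu)+E^*_\theta(\mu)-E^*_{\theta_1}(\mu)=\int_0^1M_{\theta^\sigma}(\mu)\,d\sigma .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cscK}]
(i) The class of $\theta^\sigma$ is $(\gamma-\sigma sc_1(X))/s$, so it contains a cscK metric. Consequently $M_{\theta^\sigma}$ is invariant under all $g_\xi$, and it is coercive modulo these on $T$-invariant metrics \cite{BDL20,AJL}. That is,
$$ M_{\theta^\sigma}(\mu)\geq\delta\inf_\xi E_1^*(g_\xi^*\mu)-C $$
for $T$-invariant $\mu$, where the constants may depend on $\sigma$. Applying \eqref{eq:Holder} to $g_\xi^*\mu$, with $\xi$ nearly attaining the infimum, shows that they can be chosen locally uniformly in $\sigma$. By \eqref{eq:Average}, the same inequality holds for $F$.

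It remains to pass from $F$ to $\D$. Normalize a smooth potential $u$ by $\int u\,\MA_1(0)=0$, so that Aubin's functional is $J_1(u)=-E_1(u)$. Ding's inequality $J_1(\epsilon u)\leq\epsilon^{1+1/n}J_1(u)$, valid for $0<\epsilon\leq1$ \cite{Ding}, gives
$$ E_1^*(\mu)\geq E_1(\epsilon u)-\epsilon\int u\,\mu\geq-\epsilon^{1+1/n}J_1(u)-\epsilon\int u\,\mu . $$
With $\epsilon=2^{-n}$ we get $J_1(u)\leq2N_1(u,\mu)+2^{n+1}E_1^*(\mu)$. Now let $u$ be $T$-invariant, and apply this to $g_\xi\cdot u$ and $g_\xi^*\mu_u$, which does not change $N_1$. By \eqref{eq:FreeEnergy},
$$ \D(u)=F(\mu_u)+N_1(u,\mu_u)\geq\delta'J_T(u)-C' . $$
Theorem~\ref{thm:Coercivity} gives a solution.

(ii) Let $\omega$ be the cscK metric and $\omega_u=\omega+dd^cu$. The expression
$$ \frac{(\omega_u-s\Ric\omega_u)^n-C_s\,\omega_u^n}{s\,\omega^n} $$
is a polynomial in $s$ and has mean value zero. At $s=0$ it vanishes exactly when $\omega_u$ is cscK. Its derivative in $u$ at $(s,u)=(0,0)$ is a nonzero multiple of the Lichnerowicz operator. Since $G$ is trivial, this is an isomorphism from $C^{l+4,a}$ to $C^{l,a}$ on functions of mean value zero. The implicit function theorem gives solutions $u_s$ for small $s$, and by local uniqueness they tend to zero in every $C^l$. For small $s>0$ the positivity condition in \eqref{eq:Single} holds. The solutions are smooth by Lemma~\ref{lemma:Regularity} and unique by Theorem~\ref{thm:Convexity}.

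(iii) Fix a $T$-invariant K\"ahler form $\omega\in\gamma$ and a $T$-invariant $\Omega$. For small $s$ take $\theta_1=\omega/s$ and $\theta=\omega/s-\Ric\Omega$, and let $F_s$ be the corresponding free energy. The functional $M_\omega$ is unchanged when $\omega$ is rescaled. So \eqref{eq:Holder} and \eqref{eq:Average} give
$$ |F_s-M_\omega|\leq Cs^a(1+E^*_\omega). $$
By \eqref{eq:FreeEnergy} and Lemma~\ref{lemma:Convex}, the normalized volume form $\mu_s$ of a solution minimizes $F_s$ among smooth probability volume forms. By assumption $E^*_\omega(\mu_s)$ is bounded along the sequence. Hence $\limsup M_\omega(\mu_s)\leq M_\omega(\mu)$ for every smooth $\mu$.

The solutions thus form a minimizing sequence for the K-energy in $\gamma$, with bounded energy and therefore bounded entropy. By the compactness theorem of \cite{BBEGZ}, a subsequence of their normalized potentials converges in $d_1$. The limit minimizes the lower semicontinuous extension of the K-energy \cite{BDL17}. By the regularity theorem of Chen and Cheng \cite{ChenCheng}, such a minimizer is a smooth cscK metric.
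\end{proof}

\end{document}
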